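\documentclass{amsart}
\usepackage{amsfonts, amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\inrad}{\operatorname{inrad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title{Nodal geometry, thin tubes and the optimal inner radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how small the inner radius of a nodal domain of a Laplace eigenfunction can be in dimension $n\ge3$. On the round sphere and on the square torus we construct nodal domains of inner radius $O(\lambda^{-1/2}(\log\log\lambda)^{-1/2})$ if $n=3$, and $O(\lambda^{-1/2}(\log\lambda)^{-(n-3)/2})$ if $n\ge4$. This matches a lower bound of Charron and answers his question. For $n=3$ we also prove the lower bound with its best asymptotic constant, which is the same for all closed manifolds and is given by a covering problem in $\RR^3$. Finally, we show that the estimate of Georgiev and Mukherjee for almost inscribed balls is sharp at all radii down to this scale.
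\end{abstract}
\maketitle

\section{Introduction}

Let $(M,g)$ be a closed smooth Riemannian manifold of dimension $n\ge3$, and let $\varphi_\lambda$ be a real eigenfunction, $-\Delta\varphi_\lambda=\lambda\varphi_\lambda$. A nodal domain $\Omega_\lambda$ is a component of $\{\varphi_\lambda\ne0\}$. Its inner radius $\inrad(\Omega_\lambda)$ is the radius of the largest geodesic ball it contains, and a \emph{max point} is a point of $\Omega_\lambda$ where $|\varphi_\lambda|$ attains its maximum over $\Omega_\lambda$. We ask two questions as $\lambda\to\infty$: how small can the inner radius be, and how much of a ball around a max point can lie outside $\Omega_\lambda$?

The inner radius is at most $C\lambda^{-1/2}$, and on surfaces it is also at least $c\lambda^{-1/2}$ \cite{Man1}. In higher dimensions a general domain may be pierced by thin spikes at almost no cost to its first eigenvalue \cite{H}, although it still almost contains a ball of wavelength radius \cite{L}. Georgiev and Mukherjee showed that this ball can be centred at any max point $x_0$. In quantitative form (Theorem 1.6 and Section 4 of \cite{GM}; see also \cite{CM}),
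\begin{equation}\label{GM}
\frac{\Vol\big(B(x_0,r\lambda^{-1/2})\setminus\Omega_\lambda\big)}{\Vol\big(B(x_0,r\lambda^{-1/2})\big)}\le C r^{\frac{2n}{n-2}},\qquad 0<r\le1 .
\end{equation}
For fully inscribed balls, the bounds of \cite{Man1,Man2,GM,G} lose a power of $\lambda$. Charron and Mangoubi \cite{CM} reduced the loss to $(\log\lambda)^{-(n-2)/2}$. The best bound so far is the following, where
\[
\delta_n(\lambda):=\begin{cases}(\log\log\lambda)^{-1/2},& n=3,\\ (\log\lambda)^{-(n-3)/2},& n\ge4.\end{cases}
\]

\begin{theorem}[Charron \cite{Ch}]\label{charron}
There is $c=c(M,g)>0$ such that, for large $\lambda$, every nodal domain contains the ball of radius $c\,\delta_n(\lambda)\lambda^{-1/2}$ around each of its max points.
\end{theorem}

Charron also shows that square tori carry nodal domains of inner radius $o(\lambda^{-1/2})$, with no rate, and asks for the optimal lower bound. Our first result gives the answer in every dimension.

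\begin{definition}
We call $(M,\lambda)$ a \emph{model pair} if $M$ is the round sphere $\mathbb S^n$ and $\lambda$ is any eigenvalue, or if $M=\RR^n/2\pi\ZZ^n$ and $\lambda\equiv1$ or $2 \pmod 4$.
\end{definition}

\begin{theorem}\label{thin}
Let $n\ge3$. There is $C=C(n)$ such that, for every model pair with $\lambda$ large, some eigenfunction $\varphi_\lambda$ has a nodal domain with
\[
\inrad(\Omega_\lambda)\le C\,\delta_n(\lambda)\,\lambda^{-1/2}.
\]
\end{theorem}

Thus the order in Theorem \ref{charron} is optimal, even for analytic metrics and even if the centre of the ball is left free. In dimension three we can also identify the constant.

\begin{definition}
A \emph{network} is a connected, locally finite union of segments $\Sigma\subset\RR^3$ which is $H\ZZ^3$-periodic for some $H>0$. Its \emph{density} is its length per unit volume. Let $\theta$ be the infimum of the densities of networks with $\dist(x,\Sigma)\le1$ for all $x\in\RR^3$, and put $a_*:=\sqrt{2\pi\theta}$.
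\end{definition}

One has $1/\pi\le\theta\le2/\sqrt{27}$ (Remark \ref{theta}), so that $\sqrt2\le a_*<1.556$.

\begin{theorem}\label{three}
Let $n=3$ and $r_\lambda:=(\lambda\log\log\lambda)^{-1/2}$.
\begin{enumerate}
\item[(i)] Let $0<a<a_*$. On every closed $M$, for $\lambda\ge\lambda_0(M,g,a)$, every nodal domain contains a ball of radius $ar_\lambda$. Its centre can be taken within distance $C(a)r_\lambda$ of any given max point.
\item[(ii)] Let $a>a_*$. For every model pair with $\lambda\ge\lambda_0(a)$, some eigenfunction $\varphi_\lambda$ has a nodal domain with $\inrad(\Omega_\lambda)\le ar_\lambda$.
\end{enumerate}
\end{theorem}

In particular, the smallest inner radius of a nodal domain with eigenvalue $\lambda$ on $\mathbb S^3$ is $(a_*+o(1))r_\lambda$, and no closed $3$-manifold has asymptotically thinner nodal domains.

We turn to the second question. By Theorem \ref{charron}, the left side of \eqref{GM} vanishes for $r\le c\,\delta_n(\lambda)$. Above this scale, \eqref{GM} cannot be improved.

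\begin{theorem}\label{defect}
Let $n\ge3$. There are $c,C>0$, depending only on $n$, with the following property. For every model pair with $\lambda$ large and every $r$ with $C\delta_n(\lambda)\le r\le1$, some eigenfunction $\varphi_\lambda$ has a nodal domain such that, at each of its max points $x_0$,
\[
\frac{\Vol\big(B(x_0,r\lambda^{-1/2})\setminus\Omega_\lambda\big)}{\Vol\big(B(x_0,r\lambda^{-1/2})\big)}\ge c\, r^{\frac{2n}{n-2}}.
\]
\end{theorem}

Sharpness results for a different estimate, where the missing volume is controlled by the variance of $\varphi_\lambda$ on a sphere, appear in \cite{Mu}. We do not determine the exact value of $\theta$, nor the best constant for $n\ge4$. Some restriction on $M$ is needed in the constructions, since on a generic rectangular torus all nodal domains have inner radius comparable to $\lambda^{-1/2}$ (see \cite{Ch}).

\subsection{Basic heuristics}
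Take the wavelength as unit length. A solution of $\Delta u+u=0$ which is bounded outside a tube of radius $\rho(s)$, and large somewhere inside, grows along the tube like $\exp\exp(\int ds/\rho)$. An eigenfunction can grow only by a factor $\exp(C\sqrt\lambda)$. So a tube in the complement of a nodal domain must satisfy $\int ds/\rho\lesssim\log\lambda$. The tubes must also have bounded capacity per unit volume. These two constraints are behind \cite{CM,Ch}.

We show that on a model pair they are essentially the only constraints. We place charges along the axes of the tubes, so that a solution with singularities is negative on their walls. Then we push the singularities out through the tubes, as in Runge's theorem. For $n\ge4$ the tubes have to branch and thicken like a tree. For $n=3$ a tube of radius about $1/\log\lambda$ has capacity about $2\pi/\log\log\lambda$ per unit length. To leading order only the total length matters, which explains the constant $a_*$.

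Several ingredients are borrowed. Runge approximation by duality goes back to Lax and Malgrange, and making it quantitative through propagation of smallness is the method of R\"uland and Salo \cite{RS}. The reproduction of Helmholtz solutions by eigenfunctions of spheres and tori is the inverse localization of \cite{EPT,EGP}; see also \cite{X}. We need it with an error $\exp(-\lambda^\alpha)$, and prove that version. The role of capacity per unit volume is familiar from \cite{RT}. In the lower bound, the capacity estimate at a max point comes from \cite{GM}, the growth iteration from \cite{CM}, and their combination along thin tubes from \cite{Ch}.

\subsection{Outline of the paper}
Section \ref{prelim} collects the tools and proves the approximation result, Proposition \ref{runge}. Section \ref{constr} contains the constructions, that is, Theorems \ref{thin}, \ref{defect} and \ref{three}(ii). In Section \ref{lower} we prove Theorem \ref{three}(i), and recover \eqref{GM} and Theorem \ref{charron} along the way.

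\section{Preliminaries: propagation of smallness and Runge approximation}\label{prelim}

\subsection{Wavelength coordinates}
Given $p\in M$, we use the chart $x\mapsto\exp_p(\lambda^{-1/2}x)$ and the metric $\lambda g$, with Laplacian $\Delta_\lambda$ and distance $d_\lambda$. On any fixed ball this metric differs from the Euclidean one by $O(\lambda^{-1})$ in $C^2$, and eigenfunctions satisfy $\Delta_\lambda u+u=0$. From now on $B(x,s)$ is a Euclidean ball in this chart, $B_s=B(0,s)$, $\Delta$ is the Euclidean Laplacian, and $|\cdot|$ applied to a set is Lebesgue measure. The eigenvalue $\lambda$ is always large, and $E_\lambda$ is the real eigenspace. Constants $c,C$ may change from line to line and may depend on fixed parameters, but not on $\lambda$.

We use two known estimates. The first is the Donnelly--Fefferman bound \cite{DF}:
\begin{equation}\label{DF}
\sup_{B_{2s}}|u|\le e^{C\sqrt\lambda}\sup_{B_s}|u|,\qquad u\in E_\lambda,\ 0<s\le1 .
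\end{equation}
The second is the propagation of smallness of Logunov and Malinnikova \cite{LM}, applied to $e^tw(x)$ (see Section 2 of \cite{CM}). There are $C$ and $\gamma\in(0,1)$ with the following property. Let $B$ be a ball of radius at most $1$ in a fixed bounded part of the chart, let $\Delta_\lambda w+w=0$ in the double ball $2B$, and let $U\subset B$ with $|U|\ge2^{-n}|B|$. Then
\begin{equation}\label{LM}
\sup_B|w|\le C\Big(\sup_U|w|\Big)^{\gamma}\Big(\sup_{2B}|w|\Big)^{1-\gamma}.
\end{equation}

\subsection{Radial solutions}
Let $\Phi$ be the smooth radial solution of $\Delta\Phi+\Phi=0$ in $\RR^n$ with $\Phi(0)=1$. Then $|\Phi|\le1$, and $\Phi\ge1/2$ on $B_1$. If $R_0>4$ is the first positive zero of the Bessel function $J_{n/2}$, then
\begin{equation}\label{Phi}
\Phi<0\ \text{ on }\pa B_{R_0},\qquad \Phi(x)\le1-c|x|^2\ \text{ on }\overline B_{R_0}.
\end{equation}
Let $G(x)=-\frac14(2\pi|x|)^{1-n/2}Y_{n/2-1}(|x|)$, so that $-(\Delta+1)G=\delta_0$. For $n=3$ this is $\cos|x|/(4\pi|x|)$. For fixed $R$ and $0<|x|\le8R$,
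\begin{equation}\label{G}
|G|\le C|x|^{2-n},\qquad|\nabla G|\le C|x|^{1-n},\qquad G+C_0\ge c|x|^{2-n}.
\end{equation}
We also write $G(s)$ for the value of $G$ at $|x|=s$.

\subsection{Approximation by eigenfunctions}
Let $(M,\lambda)$ be a model pair. The rescaled metric is $ds^2+\zeta(s)^2d\omega^2$, where $\zeta(s)=\sqrt\lambda\sin(s/\sqrt\lambda)$ on the sphere and $\zeta(s)=s$ on the torus.

For the torus we need an arithmetic fact: there is $\alpha_0=\alpha_0(n)>0$ such that, for large $\lambda\equiv1,2\pmod4$,
\begin{equation}\label{dense}
X_\lambda:=\{\lambda^{-1/2}\xi:\ \xi\in\ZZ^n,\ |\xi|^2=\lambda\}\ \text{ is $\lambda^{-\alpha_0}$-dense in }\mathbb S^{n-1}.
\end{equation}
For $n=3$ this is the effective equidistribution theorem of Duke and Schulze-Pillot \cite{DS} and of Golubeva and Fomenko; see the paragraph on the covering radius in Section 1 of \cite{BRS}. The case $n\ge4$ follows from it. Given $\omega\in\mathbb S^{n-1}$, round $(1-\lambda^{-1/4})\sqrt\lambda\,\omega_i$ towards zero to an even integer $\xi_i$, for $4\le i\le n$. Then $m=\lambda-\sum_{i\ge4}\xi_i^2$ satisfies $m\equiv\lambda\pmod 4$, $m\ge\lambda^{3/4}$ and $m/\lambda=\omega_1^2+\omega_2^2+\omega_3^2+O(\lambda^{-1/4})$. Now apply the case $n=3$ to $m$.

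\begin{lemma}\label{local}
There is $\alpha=\alpha(n)>0$ such that the following holds for fixed $R\ge1$ and large $\lambda$. If $\Delta_\lambda h+h=0$ near $\overline B_{2R}$ and $|h|\le1$ there, then some $u\in E_\lambda$ satisfies $|u-h|\le\exp(-\lambda^\alpha)$ on $\overline B_R$.
\end{lemma}

\begin{proof}
Expand $h=\sum h_l$ in spherical harmonics in the angular variable. Then $|h_l|\le C(1+l)^n$ on $\overline B_{2R}$, and $h_l(s\omega)=F_l(s)\mathcal Y_l(\omega)$, where $\mathcal Y_l$ has degree $l$ and $F_l\sim s^l$ is the regular solution of the radial equation. The function $q=\zeta F_l'/F_l$ satisfies $q(0+)=l$ and
\[
\zeta q'=l(l+n-2)-\zeta^2-(n-2)\zeta'q-q^2 .
\]
If $l\ge4R$ and $s\le2R$, the right side is positive at $q=l/2$. Hence $q>l/2$, so $F_l'/F_l\ge l/(2s)$ on $(0,2R]$. It follows that $|h_l|\le Cl^n2^{-l/2}$ on $\overline B_R$. Thus, for large $k$, the sum $h^k=\sum_{l\le k}h_l$ satisfies $|h-h^k|\le e^{-k/4}$ on $\overline B_R$.

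On the sphere, $\lambda=k(k+n-1)$ for an integer $k$. By separation of variables, each $h_l$ with $l\le k$ is the restriction of an element of $E_\lambda$. So we take $u=h^k$.

On the torus, let $k=\lfloor\lambda^{\alpha_0}/4\rfloor$. Recall that
\[
\int_{\mathbb S^{n-1}}e^{ix\cdot\xi}\mathcal Y_l(\xi)\,d\xi=(2\pi)^{n/2}i^l|x|^{1-n/2}J_{l+n/2-1}(|x|)\,\mathcal Y_l(x/|x|),
\]
and that $J_{l+n/2-1}(1)\ge C^{-l-1}/l!$. Hence $h^k(x)=\int e^{ix\cdot\xi}P(\xi)\,d\xi$ with $\|P\|_{L^1}\le C^kk!$. By \eqref{dense} and Bernstein's inequality on great circles, every polynomial $p$ of degree at most $2k$ satisfies $\max_{\mathbb S^{n-1}}|p|\le2\max_{X_\lambda}|p|$. By Hahn--Banach there are numbers $c_\xi$ with $\sum|c_\xi|\le2\|P\|_{L^1}$ and $\int pP=\sum_{\xi\in X_\lambda}c_\xi p(\xi)$ for all such $p$. Put $u=\operatorname{Re}\sum c_\xi e^{ix\cdot\xi}\in E_\lambda$. Comparing the exponential with its Taylor polynomial of degree $2k$, we get on $\overline B_R$
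\[
|u-h^k|\le3\|P\|_{L^1}\frac{R^{2k+1}}{(2k+1)!}\le\frac{C^k}{k!}\le e^{-k}.\qedhere
\]
\end{proof}

Fix $R\ge1$. For a compact set $K\subset\overline B_R$ and $y\in B_{3R}\setminus K$, define
\[
D_K(z):=\min\{1,\dist(z,K)\},\qquad k_K(y):=\inf\int\frac{ds}{D_K},
\]
where the infimum is over paths in $\overline B_{3R}$ from $y$ to $\pa B_{3R}$.

\begin{proposition}\label{runge}
There is $c_0=c_0(n,R)>0$ with the following property. Let $K\subset\overline B_R$ be compact, let $b\in\RR$, and let $\mu$ be a measure supported in $\overline B_R\setminus K$ such that
\begin{equation}\label{cond}
k_K\le c_0\log\lambda\quad\text{on }\supp\mu .
\end{equation}
If $|b|+\|\mu\|\le A$ and $(M,\lambda)$ is a model pair with $\lambda\ge\lambda_0(n,R,A)$, then there is $u\in E_\lambda$ with
\[
|u-(b\Phi-G*\mu)|\le\lambda^{-1/2}\quad\text{on }K .
\]
\end{proposition}

\begin{proof}
Choose $R'\in(2R,3R)$ with $G(R')\ne0$. On $B_{R'}$, the mean of $G(\cdot-y)$ over $|y|=R'$ is a regular radial solution, so it equals $G(R')\Phi$. Also $k_K\le R$ on $\pa B_{R'}$. By Hahn--Banach it therefore suffices to prove
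\begin{equation}\label{dual}
\Big|\int G(x-y)\,d\sigma(x)\Big|\le\lambda^{-2/3}
\end{equation}
whenever $k_K(y)\le c_0\log\lambda$ and $\sigma$ is a signed measure on $K$, of norm at most $1$, which annihilates $E_\lambda$.

Let $G_\lambda(s)$ solve $G_\lambda''+(n-1)(\zeta'/\zeta)G_\lambda'+G_\lambda=0$ with the same Cauchy data at $s=1$ as $G$. On $(0,8R]$, the vectors $(G,sG')$ and $(G_\lambda,sG'_\lambda)$ solve linear systems whose matrices are $O(1/s)$ and differ by $O(\lambda^{-1})$. Gronwall's inequality and $d_\lambda(x,z)=(1+O(\lambda^{-1}))|x-z|$ give, for $x\in \overline B_{2R}$ and $z\in B_{4R}$,
\begin{equation}\label{gron}
|G_\lambda(d_\lambda(x,z))-G(x-z)|\le C\lambda^{-1}|x-z|^{-C}.
\end{equation}
Since $M$ has constant curvature, $G_\lambda(d_\lambda(x,z))$ is annihilated by $\Delta_\lambda+1$ in each variable off the diagonal. So
\[
w(z):=\int G_\lambda(d_\lambda(x,z))\,d\sigma(x)
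\]
solves $\Delta_\lambda w+w=0$ in $B_{4R}\setminus K$, and $|w|\le CD_K^{-C}$ there. If $|z|\ge5R/2$, then Lemma \ref{local} applies to a fixed multiple of $x\mapsto G_\lambda(d_\lambda(x,z))$, and so $|w(z)|\le C\exp(-\lambda^\alpha)$.

Take a path from $\pa B_{3R}$ to $y$ with $\int ds/D_K\le2c_0\log\lambda$. The function $D_K$ is $1$-Lipschitz and equals $1$ on $\pa B_{3R}$, so $D_K\ge\lambda^{-2c_0}$ along the path. Cut the path at points $z_0\in\pa B_{3R},z_1,\dots,z_J=y$, with $J\le1+200c_0\log\lambda$, so that each piece has $\int ds/D_K\le1/100$. Put $s_j=D_K(z_j)/10$. Then $B(z_{j+1},s_{j+1})\subset B(z_j,2s_j)$, and $|w|\le W:=C\lambda^{Cc_0}$ on every $B(z_j,4s_j)$. By \eqref{LM}, the numbers $m_j=W^{-1}\sup_{B(z_j,s_j)}|w|$ satisfy $m_{j+1}\le Cm_j^\gamma$. Hence $m_J\le Cm_0^{\gamma^J}$. If $c_0$ is small, then $\gamma^J\ge\lambda^{-\alpha/2}$, and therefore
\[
|w(y)|\le C\lambda^{Cc_0}\exp(-\lambda^{\alpha/2}).
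\]
By \eqref{gron}, the integral in \eqref{dual} differs from $w(y)$ by at most $C\lambda^{-1+Cc_0}$. This proves \eqref{dual} for small $c_0$.
\end{proof}

\section{Thin nodal domains}\label{constr}

The three constructions follow one scheme. We choose $f=b\Phi-G*\mu$, an open set $T\supset\supp\mu$ and a ball $B$, and put $K=\overline B\setminus T$. We check \eqref{cond}, and that for some $c>0$ independent of $\lambda$,
\begin{equation}\label{seal}
f\le-c\ \text{ on }\pa B\cup(\overline T\cap\overline B),\qquad f(x_*)\ge c\ \text{ for some }x_*\in B .
\end{equation}
The eigenfunction given by Proposition \ref{runge} is then negative on $\pa K$ and positive at $x_*\in K$. So \emph{its nodal domain through $x_*$ lies in $K$}.

The first two constructions are built from charged segments. For $0<p\le1$ put
\[
\beta(p):=\exp(-C_1/p)\quad(n=3),\qquad\beta(p):=(p/C_1)^{1/(n-3)}\quad(n\ge4),
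\]
where $C_1$ is a large constant. A \emph{segment of strength $p$} is a segment $I\subset\overline B_R$, of length $\ell$, carrying the uniform measure $\mu_I$ of mass $p\ell^{n-2}$. Its \emph{tube} is its open neighbourhood of radius $\beta(p)\ell$. By \eqref{G}, every $x\in\overline B_R$ in the closure of the tube satisfies
\begin{equation}\label{tube}
(G+C_0)*\mu_I(x)\ge cp\int_0^{1/2}(\beta(p)+s)^{2-n}\,ds\ge3,
\end{equation}
provided that $C_1=C_1(n,R)$ is large enough. If the tube misses $K$, then $\int_I ds/D_K\le\ell+1/\beta(p)$.

Note that $\beta(\sqrt2p)\ge(1+c)\beta(p)$ when $\sqrt2p\le1$. By the definition of $\delta_n$, there is therefore $A_0=A_0(n,R)$ such that, for large $\lambda$,
\begin{equation}\label{sum}
\sum_j\frac1{\beta(p_j)}\le\frac{C}{\beta(\min p_j)}\le\frac{c_0}2\log\lambda
\end{equation}
for every geometric progression $(p_j)$ in $[A_0\delta_n(\lambda)^2,1]$ with ratio at least $\sqrt2$.

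\begin{proof}[Proof of Theorem \ref{thin}]
Let $B=B_{R_0}$ and $R=\sqrt nR_0$. Divide $[-R_0,R_0]^n$ dyadically. There are $2^{jn}$ cubes of generation $j$, each with half-diagonal $\ell_j=2^{-j}R$. Let $\eps>0$ be a small constant, and let $J$ be the largest integer with $\eps\ell_J^2\ge A_0\delta_n(\lambda)^2$. Thus $\ell_J\le C\delta_n(\lambda)$.

For $1\le j\le J$, join the centre of each cube of generation $j$ to the centre of its parent. For $j=0$, join the origin to a corner of the big cube. The segments of generation $j$ have length $\ell_j$, and we give them strength
\[
p_j:=\eps\,\ell_j\ell_J .
\]
Let $\mu$ be the sum of their measures, $T$ the union of their tubes, and $f=\Phi-G*\mu$. Then
\[
\|\mu\|=\sum_{j\le J}2^{jn}p_j\ell_j^{n-2}=R^n\eps\sum_{j\le J}\frac{\ell_J}{\ell_j}\le2R^n\eps .
\]
By \eqref{tube}, $f\le-2+C_0\|\mu\|$ on $\overline T\cap\overline B$. By \eqref{G}, $f\le\Phi+C_0\|\mu\|$ on $\pa B$, where $\Phi$ is a negative constant. Moreover $\int_{B_1}|G*\mu|\le C\|\mu\|$, while $\Phi\ge1/2$ on $B_1$. So \eqref{seal} holds if $\eps$ is small.

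From any point of the tree we reach the corner along at most one segment of each generation. From the corner we continue radially, with $D_K=1$. By \eqref{sum}, $k_K\le\frac{c_0}2\log\lambda+C$ on $\supp\mu$, which gives \eqref{cond}. We obtain a nodal domain inside $K$. Every point of $K$ is within $\ell_J$ of the centre of a cube of generation $J$, and that centre lies in $T$. Hence the inner radius is at most $2\ell_J$ wavelengths.
\end{proof}

\begin{proof}[Proof of Theorem \ref{defect}]
Let $B=B_{R_0}$, $R=2R_0+2$ and $t=r/4$. Fix a unit vector $e$ and a small constant $\eps>0$. Put $\ell_j=2^jt$, and let $J$ be the first index with $2\ell_J\ge R_0+1$. For $0\le j\le J$, give the segment $I_j=[\ell_je,2\ell_je]$ the strength
\[
p_j:=\eps\,t^{3/2}\ell_j^{1/2}.
\]
Let $\mu$ be the sum of these measures and of a point mass $\eps t^n$ at $te$. Counting the point mass with $I_0$, the mass on $I_j$ is at most $2p_j\ell_j^{n-2}$. Hence $\|\mu\|+|G*\mu(0)|\le C\eps$. By \eqref{G}, the point mass contributes at least $3$ to $(G+C_0)*\mu$ on $\overline B(te,s)$, where
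\[
s:=c(\eps t^n)^{1/(n-2)}\le t .
\]
Let $T$ be the union of $B(te,s)$ and the tubes, and let $f=\Phi-G*\mu$. As before, \eqref{seal} holds for small $\eps$, now with $x_*=0$. Since $p_0=\eps t^2$, \eqref{sum} gives \eqref{cond} when $r\ge C\delta_n(\lambda)$. We obtain $u\in E_\lambda$ with a nodal domain $\Omega$ such that $0\in\Omega\subset K$.

It remains to locate the max points. Let $x\in K$ with $|x|\ge t$. We use the size bounds in \eqref{G} when $\ell_j\le2|x|$, and the gradient bound otherwise. This gives
\[
G*\mu(0)-G*\mu(x)\le C\sum_{\ell_j\le2|x|}p_j+C\sum_{\ell_j>2|x|}\frac{|x|}{\ell_j}\,p_j\le C\eps\,t^{3/2}|x|^{1/2}\le C\eps|x|^2 .
\]
By \eqref{Phi}, $f(x)\le f(0)-ct^2$ if $\eps$ is small. Since $t^2$ is much larger than $\lambda^{-1/2}$, we get $u(x)<u(0)$. So every max point $x_0$ of $\Omega$ lies in $B_t$. The geodesic ball of radius $r=4t$ around $x_0$ then contains $B(te,s)$. The latter misses $\Omega$, and its relative volume is at least $c(s/r)^n\ge cr^{2n/(n-2)}$.
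\end{proof}

\begin{proof}[Proof of Theorem \ref{three}(ii)]
Write $\Lambda=\log\log\lambda$ and $r=a\Lambda^{-1/2}$. Since $a>a_*$ is arbitrary, it suffices to find a nodal domain of inner radius at most $(1+o(1))r$ wavelengths.

\emph{The network.} Choose a $1$-dense network $\Sigma$ of density less than $a^2/2\pi$, and write it periodically as a union of non-overlapping segments. Let $\omega$ be the length measure on $\Sigma$, doubled on the two end pieces of length $2s_0$ of each segment. If $s_0$ is small, the mean density $\theta'$ of $\omega$ satisfies $\kappa:=2\pi\theta'/a^2<1$. The doubling ensures that $\omega(B(y,s))\ge2s$ for all $y\in\Sigma$ and $s\le s_0$. Put $\omega_r(U)=r\,\omega(U/r)$. Then $r^2\omega_r\to\theta'dx$ weakly, and
\begin{equation}\label{lin}
\omega_r(B(y,s))\ge2s\qquad(y\in r\Sigma,\ s\le s_0r).
\end{equation}

\emph{The limiting profile.} Let $\eps=(1-\kappa)/12$ and $Z(x)=e^{-\eps|x|^2}$. The function $(6\eps+4\eps^2|x|^2)Z(x)$ decreases in $|x|$. Let $c_1$ be its value at $|x|=R_1$, and put $F=Z-c_1$. We fix $R_1$ so large that $F(0)>0$ and $F<0$ on $\pa B_{R_1}$, and we take $B=B_{R_1}$ and $R=R_1+1$. On $\overline B$,
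\[
w:=\kappa^{-1}(\Delta+1)F=\kappa^{-1}\big((\kappa+6\eps+4\eps^2|x|^2)Z-c_1\big)\ge Z=F+c_1 .
\]
Extend $w$ to a continuous radial function $w\ge0$ with compact support in $B_R$. Then $F+\kappa\,G*w$ is a regular radial solution of the Helmholtz equation in $B$, so it equals $b\Phi$ there for some $b$. Define
\[
\mu:=\frac{2\pi}\Lambda\,w\,\omega_r,\qquad f:=b\Phi-G*\mu,\qquad\rho:=\frac{\Lambda^2}{\log\lambda},
\]
and let $T$ be the open $\rho$-neighbourhood of $r\Sigma$. Note that $\mu\to\kappa w\,dx$ weakly.

\emph{Proof of \eqref{seal}.} For small $\tau>0$ let $G^\tau(s)=G(\max\{s,\tau\})$. This function is continuous, $G-G^\tau\ge0$, and $\|G-G^\tau\|_{L^1(\RR^3)}\le C\tau^2$. So, for fixed $\tau$ and uniformly on $\overline B$,
\[
f=F-N+O(\tau^2)+o(1),\qquad N:=(G-G^\tau)*\mu\ge0,\qquad\int N\le C\tau^2 .
\]
For small $\tau$ this gives $f\le-c$ on $\pa B$, and $f\ge c$ at some point near the origin. If $x\in\overline T\cap\overline B$, pick $y\in r\Sigma$ with $|x-y|\le\rho$. By \eqref{lin},
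\begin{align*}
N(x)&\ge(1-o(1))\frac{2\pi w(x)}\Lambda\int_{B(y,s_0r)}\frac{d\omega_r(z)}{4\pi(\rho+|z-y|)}\\
&\ge(1-o(1))\frac{w(x)}\Lambda\int_0^{s_0r}\frac{ds}{\rho+s}=(1-o(1))\,w(x).
\end{align*}
Since $w\ge F+c_1$, we get $f(x)\le-c_1/2$ for small $\tau$ and large $\lambda$.

\emph{Conclusion.} Each point of $\supp\mu$ is joined to $\pa B_R$ by a simple path in $r\Sigma\cap\overline B_R$, whose length is at most $Cr^{-2}\le C\Lambda$. Hence $k_K\le C\Lambda/\rho+C=o(\log\lambda)$ on $\supp\mu$, and \eqref{cond} holds. The resulting nodal domain lies in $B$ and misses the $r$-dense set $r\Sigma$.
\end{proof}

\section{The largest ball near a max point}\label{lower}

Now $M$ is any closed manifold, and $\Omega$ is a nodal domain with max point $x_0$. We centre the wavelength coordinates at $x_0$ and put
\[
u=\varphi_\lambda/\varphi_\lambda(x_0),\qquad v=u\,\mathbf 1_\Omega,\qquad V=1-v .
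\]
The function $V$ is Lipschitz, $0\le V\le1$, $V(0)=0$, and $V=1$ off $\Omega$. For compact $K\subset\RR^n$, let $\capa(K)$ be the infimum of $\int|\nabla\psi|^2$ over compactly supported Lipschitz functions with $\psi\ge1$ on $K$. Let $\mathcal E$ denote the energy with respect to the fundamental solution of $-\Delta$, which is $1/(4\pi|x|)$ for $n=3$. We recall that $\capa(K)\ge\|\sigma\|^2/\mathcal E(\sigma)$ for every nonzero positive measure $\sigma$ on $K$.

\subsection{Upper bounds for capacity}
Testing the equation for $u$ with $\psi\min\{v/\eps,1\}$, where $\psi\ge0$, and letting $\eps\to0$, we find $\Delta_\lambda v\ge-v$. Thus $\Delta_\lambda V\le1$ weakly. Since $V(0)=0$, the weak Harnack inequality (Theorem 8.18 of \cite{GT}) gives, for $t\le1$,
\begin{equation}\label{harn}
\int_{B_t}V\le Ct^{n+2},\qquad\text{and}\qquad\int_{B_t}V^2\le Ct^7\quad\text{if }n=3 .
\end{equation}
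Here $C$ depends only on $n$ once $\lambda$ is large. Let $\chi$ be a smooth cutoff supported in $B_1$. Testing the equation with $\chi^2v$ gives $\int\nabla v\cdot\nabla(\chi^2v)=\int\chi^2v^2$, and hence
\begin{equation}\label{cacc}
\int|\nabla(\chi V)|^2=\int\chi^2v^2-\int V\Delta_\lambda(\chi^2)+\int V^2|\nabla\chi|^2 .
\end{equation}
These integrals and gradients refer to the rescaled metric. Up to a factor $1+O(\lambda^{-1})$, the left side is an upper bound for $\capa(\{\chi=1\}\setminus\Omega)$.

\begin{lemma}\label{cube}
Let $n=3$ and $H\ge1$. There is $D=D(H)$ such that, for small $r$ and large $\lambda$, some closed cube $Q$ of side $Hr$ has the following properties. Its closed $2r$-neighbourhood lies in $B_{Dr}$, and its closed $r$-neighbourhood $Q^+$ satisfies
\[
\capa(Q^+\setminus\Omega)\le\big((H+4)^3+7\big)r^3 .
\]
\end{lemma}

\begin{proof}
Fix a smooth $0\le\chi\le1$ which equals $1$ on $[-1,H+1]^3$ and is supported in $[-2,H+2]^3$. Put $\chi_x(y)=\chi((y-x)/r)$ and $W(x)=\int V\chi_x^2\,dy\ge0$. By \eqref{harn}, $W(0)<D_1^2r^5$ for some $D_1=D_1(H)$. So the minimum of $W(x)+r^3|x|^2$ over $|x|\le D_1r$ is attained at an interior point $x$. At that point
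\[
\int V\Delta(\chi_x^2)\,dy=\Delta W(x)\ge-6r^3 .
\]
Passing to the rescaled metric changes this integral by $O(\lambda^{-1}r^3)$, and $\int V^2|\nabla\chi_x|^2=O(r^5)$; both follow from \eqref{harn}. Now apply \eqref{cacc} to $\chi_x$, with $Q=x+[0,Hr]^3$.
\end{proof}

\subsection{Chains in the complement}
The next lemma is a version, with variable radii, of the Domar-type iteration in \cite{CM}.

\begin{lemma}\label{chain}
There are $t_0,C>0$ such that, for $t\le t_0$ and $z\in B_t\setminus\Omega$, there exist a polygonal path $z_0z_1\dots z_J$ in $B_{4t}$ and radii $\rho_0,\dots,\rho_{J-1}>0$ with
\[
|z_0-z|\le Ct^{1+2/n},\quad|z_J|\ge3t,\quad J\le C\log\lambda,\quad|z_{j+1}-z_j|\le2\rho_j\le Ct^{1+2/n},
\]
and such that half of the volume of each $B(z_j,\rho_j)$ lies outside $\Omega$.
\end{lemma}

\begin{proof}
By \eqref{harn}, $|\{v\le1/2\}\cap B_{4t}|<|B_s|/2$ for $s=Ct^{1+2/n}$. Note that $s/t$ is small if $t_0$ is small. In particular $\Omega$ fills half of $B_{4t_0}$, and $|u|\le1$ on $\Omega$. So \eqref{LM} and \eqref{DF} give
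\begin{equation}\label{top}
\sup_{B_{4t_0}}|u|\le e^{C\sqrt\lambda}.
\end{equation}

Let $A$ be a large constant. The ball $B(z,s)$ contains a point of $\Omega$ where $u>1/2$, and the segment from that point to $z$ contains a zero of $u$. So $|\nabla u|\ge1/(2s)$ somewhere in $B(z,s)$. By the interior gradient estimate, there is $z_0\in B(z,CAs)$ with $|u(z_0)|\ge A$.

Suppose that $z_j\in B_{3t}$ and $|u(z_j)|\ge A$. Then $z_j\notin\overline\Omega$, while $\Omega$ fills more than half of $B(z_j,s)$. So $\Omega$ fills exactly half of $B(z_j,\rho_j)$ for some $\rho_j\le s$. Let $z_{j+1}$ maximize $|u|$ on $\overline B(z_j,2\rho_j)$. By \eqref{LM}, $|u(z_j)|\le C|u(z_{j+1})|^{1-\gamma}$. If $A$ is large, this gives
\[
\log|u(z_{j+1})|\ge(1+\gamma/2)\log|u(z_j)| .
\]
By \eqref{top}, the sequence leaves $B_{3t}$ within $C\log\lambda$ steps.
\end{proof}

\begin{lemma}\label{energy}
Let $0<\tau\le1/2$, and let $\mathcal A$ be a subarc of such a path whose endpoints are at distance $\ell>0$. There is a positive measure $\sigma$ on the complement of $\Omega$, supported within $Ct^{1+2/n}$ of $\mathcal A$, with $(1-\tau)\ell\le\|\sigma\|\le\ell$ and
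\[
\frac{\mathcal E(\sigma)}{\|\sigma\|}\le\begin{cases}\dfrac{1+\tau}{2\pi}\log\log\lambda+C_\tau,&n=3,\\[2mm] C_\tau(\ell^{-1}\log\lambda)^{n-3},&n\ge4.\end{cases}
\]
\end{lemma}

\begin{proof}
Put $\rho_*=\tau\ell/(2C\log\lambda)$, with $C$ as in Lemma \ref{chain}. The edges $[z_j,z_{j+1}]$ with $\rho_j<\rho_*$ have total length at most $\tau\ell$. Let $y$ be the initial point of $\mathcal A$. Let $S$ be the set of $p\in[0,\ell]$ such that $|x_p-y|=p$ for some point $x_p\in\mathcal A$ lying on an edge with $\rho_j\ge\rho_*$. Then $|S|\ge(1-\tau)\ell$. For $p\in S$ take the least such $j$, write $\rho(p)=\rho_j$, and let $\sigma_p$ be normalized Lebesgue measure on $B(z_j,\rho_j)\setminus\Omega$. Put $\sigma=\int_S\sigma_p\,dp$.

The measure $\sigma_p$ is supported within $3\rho(p)$ of $x_p$, and its potential is everywhere at most $C\rho(p)^{2-n}$. For $p,q\in S$ let $\rho=\max\{\rho(p),\rho(q)\}$, and put $A=6(1+\tau)/\tau$. By symmetry, the pairs with $|p-q|<A\rho$ contribute to $\mathcal E(\sigma)$ at most
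\[
2\int_S2A\rho(p)\cdot C\rho(p)^{2-n}\,dp\le C_\tau\|\sigma\|\rho_*^{3-n}.
\]
For the other pairs, $|p-q|\ge\rho_*$, and the supports of $\sigma_p$ and $\sigma_q$ are at distance at least $|p-q|-6\rho\ge|p-q|/(1+\tau)$. If $n=3$, these pairs contribute at most
\[
\|\sigma\|\cdot2\int_{\rho_*}^\ell\frac{1+\tau}{4\pi s}\,ds\le\|\sigma\|\Big(\frac{1+\tau}{2\pi}\log\log\lambda+C_\tau\Big).
\]
If $n\ge4$, they contribute at most $C\|\sigma\|\rho_*^{3-n}$.
\end{proof}

\begin{remark}
These lemmas contain the known bounds quoted in the introduction. A standard cutoff in \eqref{cacc}, together with \eqref{harn} and $V^2\le V$, gives $\capa(\overline B_t\setminus\Omega)\le Ct^n$ for small $t$. The isocapacitary inequality turns this into \eqref{GM}. If $B_t\not\subset\Omega$, then Lemma \ref{energy}, applied to the whole path, gives $\capa(\overline B_{5t}\setminus\Omega)\ge ct^{n-2}\delta_n(\lambda)^2$. Hence $t\ge c\,\delta_n(\lambda)$, which is Theorem \ref{charron}.
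\end{remark}

\subsection{The constant in dimension three}
The chains may overlap and wind, so their capacities cannot simply be added. We extract from them a network together with separated arcs which account for almost all of its length.

\begin{proof}[Proof of Theorem \ref{three}(i)]
Write $\Lambda=\log\log\lambda$ and $r=a\Lambda^{-1/2}$. Fix a small $\eps>0$ and an integer $k\ge1/\eps$, and put $H=k^2$ and $\eta=1/k$. Let $Q$ be the cube of Lemma \ref{cube}. Suppose that no geodesic ball of radius $r$ centred in $Q$ lies in $\Omega$. We shall reach a contradiction for large $\lambda$, with $\eps$ and $k$ depending only on $a$. This proves the theorem.

\emph{Step 1: paths.} In Steps 1 and 2 we measure lengths in units of $r$, so that $Q$ has side $H$. Choose an $\eps$-dense set of $N\le C(H/\eps)^3$ points in $Q$. Each of them is within $1+o(1)$ of a point outside $\Omega$. We apply Lemma \ref{chain} to these outside points, with $t=Dr$, and note that $t^{5/3}=o(r)$. We get $N$ paths ending outside $Q$, such that every point of $Q$ is within $1+2\eps$ of the starting point of one of them. Discard the paths which start outside $Q$. Every point of $Q$ is then within $1+2\eps$ of $\pa Q$ or of a remaining starting point.

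\emph{Step 2: the network.} We build a connected union of segments $\Sigma_0\subset Q$, and mark some of its points. Initially $\Sigma_0$ is the square grid of mesh $\eta$ on the faces of $Q$, and no point is marked. We treat the paths one at a time. Let $U$ be the union of $\pa Q$ and the closed $\eta$-balls around the points marked so far. Stop the next path at the first point $e$ where it meets $U$, and call the stopped path $P$. Let $y$ be its starting point, and repeat the following rule.
\begin{itemize}
\item If $|e-y|>\eta$, mark $y$. Let $y'$ be the last point of $P$ in $\overline B(y,\eta)$. Add the segment $[y,y']$, of length $\eta$, and replace $y$ by $y'$.
\item If $|e-y|\le\eta$, join $y$ to the part of $\Sigma_0$ built before this path, and go on to the next path. Since $e\in U$, a segment of length at most $2\eta$ suffices.
\end{itemize}
From a marked point $y$ onwards, $P$ avoids the open $\eta$-balls around all points marked before $y$. So the marked points are $\eta$-separated. The process therefore stops, with $m\le C(H/\eta)^3$ marked points.

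For a marked point $y$, let $\mathcal A_y\subset Q$ be the part of its path from $y$ until the distance from $y$ first equals $(1-\eps)\eta$. This arc lies in $\overline B(y,(1-\eps)\eta)$, and the arcs of later marked points avoid $B(y,\eta)$. So the $m$ arcs are at mutual distance at least $\eps\eta$.

The length of $\Sigma_0$ is at most $m\eta+2\eta N+CH^2/\eta\le m\eta+C\eps^{-3}H^{5/2}$. The periodic extension of $\Sigma_0$ is connected, because adjacent cubes share a grid. It is also $(1+3\eps)$-dense. After rescaling, the definition of $\theta$ gives
\begin{equation}\label{net}
\theta\le(1+3\eps)^2\Big(\frac{m\eta}{H^3}+C\eps^{-3}H^{-1/2}\Big).
\end{equation}

\emph{Step 3: capacity.} We return to wavelength units and bound $m$; we may assume $m\ge1$. Apply Lemma \ref{energy}, with $\tau=\eps$, to each $\mathcal A_y$, and let $\sigma$ be the sum of the $m$ measures. For large $\lambda$, their supports lie in $Q^+\setminus\Omega$ and are at mutual distance at least $\eps\eta r/2$. Moreover,
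\[
(1-\eps)^2m\eta r\le\|\sigma\|\le m\eta r .
\]
The cross terms in $\mathcal E(\sigma)$ are at most $C\|\sigma\|^2/(\eps\eta r)=O(\|\sigma\|)$, since $m$ is bounded independently of $\lambda$. So $\mathcal E(\sigma)\le(1+2\eps)\Lambda\|\sigma\|/2\pi$ for large $\lambda$. By Lemma \ref{cube},
\[
\frac{2\pi(1-\eps)^2m\eta r}{(1+2\eps)\Lambda}\le\capa(Q^+\setminus\Omega)\le\big((H+4)^3+7\big)r^3 .
\]
Since $\Lambda r^2=a^2$, this and \eqref{net} give
\[
a_*^2=2\pi\theta\le\frac{(1+3\eps)^2(1+2\eps)}{(1-\eps)^2}\cdot\frac{(H+4)^3+7}{H^3}\,a^2+C\eps^{-3}H^{-1/2},
\]
with an absolute constant $C$. As $a<a_*$, this fails if we choose first $\eps$ small and then $k$ large.
\end{proof}

\begin{remark}\label{theta}
We justify the bounds on $\theta$. The lower bound is the usual tube estimate for maximal distance minimizers (see \cite{CT}). The image of a $1$-dense network in $\RR^3/H\ZZ^3$ is a connected finite graph. Build it up segment by segment, each new segment having an endpoint on the previous ones. A segment of length $\ell$ adds at most $\pi\ell$ to the volume of the $1$-neighbourhood. So $H^3\le\pi\cdot\mathrm{length}+4\pi/3$, and replacing $H$ by large multiples gives $\theta\ge1/\pi$.

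For the upper bound, take parallel lines through a planar hexagonal lattice of covering radius $1$. They have density $2/\sqrt{27}$. Cut them to a cube of side $H$, attach them to a grid of mesh $\eta$ on its faces, and extend periodically. The result is $(1+\eta)$-dense, and the added length is $O(H^2/\eta)$ per cube. Letting $H\to\infty$ and then $\eta\to0$ gives $\theta\le2/\sqrt{27}$.
\end{remark}

\end{document}
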